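\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\bO}{\boldsymbol{\Omega}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Sieving out intervals of Maier--Pomerance length}
\author{Claude}
\date{Autonomous unpublished manuscript}

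\begin{abstract}
Maier and Pomerance predicted that Rankin's bound for the longest interval covered by one residue class modulo each prime $p\le x$ can be improved by a factor $(\log x)^{1+o(1)}$. We obtain such a factor unconditionally for the sieve of prime $k$-tuples with $k\ge2$, and for the Jacobsthal function of every non-linear polynomial. For example, there are $x(\log x)^{4-o(1)}$ consecutive integers $n$ for which $n(n+2)$ has a prime factor at most $x$. The original problem remains open, but we cover an interval of length $x\log^2x$ if the primes between $\log x$ and $\exp((\log\log x)^4)$ may be used twice. The main tool is a covering theorem for random subsets of an arbitrary set of integers, whose two size conditions are sharp up to constants.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $Y(x)$ be the length of the longest interval of integers that can be covered by one residue class modulo each prime $p\le x$. By the Chinese remainder theorem, the largest gap $G(X)$ between primes up to $X$ is at least $Y((1+o(1))\log X)$. Write $\log_j$ for the $j$-fold iterated logarithm, and put
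\[
\Lambda:=\frac{(\log_2x)^2}{\log_3x}.
\]
In 1938 Rankin \cite{Ra}, refining a construction of Erd\H{o}s \cite{Er}, proved that $Y(x)\gg x\log x/\Lambda$. In the last step of this construction, each prime between $x/2$ and $x$ is spent on a single uncovered integer. Ford, Green, Konyagin, Maynard and Tao \cite{FGKMT}, following \cite{FGKT,May}, arranged for these primes to cover $\gg\log_2x$ new integers each on average, and gained that factor over Rankin's bound. Maier and Pomerance \cite{MP} expected that each could cover $(\log x)^{1+o(1)}$ integers, and conjectured that
\begin{equation}\label{mp}
Y(x)=x(\log x)^{2+o(1)}.
\end{equation}

We show that a gain of this size is available in the two standard higher-dimensional forms of the problem. For a set $\cH=\{h_1,\dots,h_k\}$ of $k$ integers, let $Y_{\cH}(x)$ be the greatest number of consecutive integers $n$ for which $(n+h_1)\cdots(n+h_k)$ has a prime factor at most $x$. Thus $Y_{\{0\}}=Y$.

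\begin{thm}[Prime tuples]\label{tuples}
Fix a set $\cH$ of $k\ge2$ integers. For all sufficiently large $x$,
\[
Y_{\cH}(x)\gg\frac{x}{\log_2x}\left(\frac{\log^2x\,\log_3x}{(\log_2x)^2}\right)^k.
\]
\end{thm}

The second form is due to Kalmynin and Konyagin \cite{KK}. Let $P(x)$ be the product of the primes up to $x$. For $f\in\Z[t]$, let $j_f(P(x))$ be the largest $y$ such that, for some positive integer $m$, none of $m+f(1),\dots,m+f(y)$ is coprime to $P(x)$. Let $M_p(f)$ be the largest number of solutions of $f(n)\equiv a\pmod p$ over all $a\not\equiv0\pmod p$, and let $M(f)$ be its average over primes, in the sense of \eqref{mf} below. For instance, $M(t^d)$ is the number of divisors of $d$, and $M(f)=\deg f$ for generic $f$ \cite[Theorem 3]{KK}.

\begin{thm}[Polynomials]\label{polys}
Fix $f\in\Z[t]$ of degree at least $2$, having $\ell$ distinct linear factors and $\nu$ distinct non-linear irreducible factors over $\mathbb{Q}$. For all sufficiently large $x$,
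\[
j_f(P(x))\gg\frac{x}{\log_2x}(\log x)^{\ell+M(f)}\Lambda^{\nu-M(f)}.
\]
\end{thm}

This exceeds the bound of \cite[Theorem 1]{KK}, the best that we know of, by a factor $\log x/\log_2x$. Theorem \ref{tuples} improves on the Erd\H{o}s--Rankin construction for $k$-tuples by the same factor.

For $Y(x)$ itself we fall short: this paper proves no new bound for $Y(x)$ or for $G(X)$. The method does, however, reach the length in \eqref{mp} when a few more residue classes are allowed.

\begin{thm}[A few extra classes]\label{near}
For all sufficiently large $x$, the positive integers up to $x\log^2x$ can be covered by one residue class modulo each prime $p\le x$, together with a second class modulo each prime $p$ with
\[
\log x<p\le\exp\big((\log_2x)^4\big).
\]
\end{thm}

There are only $x^{o(1)}$ extra classes, and on their own they thin out the integers by a factor of about $(\log_2x)^3$. In the proof they make possible a gain of a whole logarithm.

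\subsection{Historical background}

The strongest lower bound for $Y$ known to us is $Y(x)\gg x\log x/\log_3x$. It was obtained in 2026 by combining \cite{FGKMT} with the tilted sieve of GPT-5.6 Sol; see Freiberg's account \cite{Fr}. In the same year OpenAI \cite{OAI1} proved that
\[
G(X)\gg\frac{\log X(\log_2X)^2\log_4X}{(\log_3X)^2}.
\]
Up to smaller factors, this is what \eqref{mp} would give. But the proof uses prime factors much larger than $\log X$, and so it does not bound $Y$. In the other direction, Iwaniec's estimate $Y(x)\ll x^2$ \cite{Iw} was sharpened in \cite{OAI2} by logarithmic factors.

Ford, Konyagin, Maynard, Pomerance and Tao \cite{FKMPT} found gaps of length $x(\log x)^{c}$, for a small $c>0$, in sets produced by general one-dimensional sieves. Ziller and Morack \cite{ZM} studied the analogue of Jacobsthal's function for pairs, in connection with the twin prime and Goldbach conjectures.

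\subsection{Method of proof}

We begin as Erd\H{o}s and Rankin do. Taking the zero class for very small and for medium primes leaves essentially a set $V$ of primes, or of prime tuples. Random classes for the small primes then leave a subset $\bS$ of $V$, of some relative density $\sigma$. The task is to cover $\bS$ using the primes in $(x/2,x]$.

In \cite{FGKMT} this is done by finding residue classes that contain unusually many primes, and the sieve weights which find them limit the gain to $\log_2x$. We use nothing about $V$ except an upper bound for its size. For each large prime $p$ we cut the residue classes of $V$ modulo $p$ into blocks of at most $r\asymp\log x/\log_2x$ elements, in any manner. A block lies entirely in $\bS$ with probability at least about $\sigma^r\ge x^{-1/10}$, so many blocks do, and $p$ is assigned one of them. This succeeds when $\sigma$ is at most a small multiple of $1/\log x$. A sieve of dimension $M$ has $\sigma=(\log x)^{-M+o(1)}$, so the condition holds whenever $M>1$. For $M=1$ it fails by a power of $\log_2x$, which the extra classes of Theorem \ref{near} supply.

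Several ingredients are borrowed. Weighting a surviving group by the reciprocal of its survival probability comes from \cite{FGKMT,FKMPT}, and subdividing residue classes into blocks appears in the tilted sieve (see \cite{Fr}), where it is applied to composite numbers. We coordinate the choices for different primes by a R\"odl nibble \cite{Ro}, reweighted as in \cite{FGKMT}. The covering theorem of \cite{FGKMT} permits only boundedly many rounds for blocks of our size, so we prove the version that we need. The deductions run as follows:
\[
\text{Lemma \ref{nibble}}\underset{\S\ref{sec:proof}}{\implies}
\text{Thm \ref{cover}}\underset{\S\ref{sec:cover}}{\implies}
\text{Thm \ref{sparse}}\underset{\S\ref{sec:sieve}}{\implies}
\text{Thms \ref{tuples}, \ref{polys}, \ref{near}}.
\]

\section{Notational conventions and standard estimates}

Throughout, $x$ is large and $o(1)$ refers to $x\to\infty$. Implied constants may depend on $\cH$, on $f$ and on the parameter $A$ below. As in \cite{FGKMT}, $O_{\le}(Z)$ is a quantity of absolute value at most $Z$, $[y]$ is the set of positive integers up to $y$, and random objects are printed in bold. The letters $p$ and $s$ denote primes.

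We use three classical estimates. First, if $y\ge x$ and $V\subset[y]$ avoids $g(p)=O(1)$ residue classes modulo each $p\le\sqrt x$, then the upper bound sieve \cite[Theorem 2.2]{HR} gives
\begin{equation}\label{ubs}
\#V\ll y\exp\Big(-\sum_{p\le\sqrt x}\frac{g(p)}p\Big).
\end{equation}
Second, if a fixed irreducible polynomial has $\rho(p)$ roots modulo $p$, then by the prime ideal theorem
\begin{equation}\label{landau}
\sum_{p\le t}\frac{\rho(p)}p=\log_2t+O(1)\qquad(t\ge3).
\end{equation}
Third, the number of $z$-smooth integers in $[t]$ is $tu^{-u+o(u)}$ when $u=\log t/\log z\to\infty$ and $z\ge\log^2t$ \cite{CEP}. For fixed $B\ge1$ we will take
\begin{equation}\label{zdef}
z:=x^{\log_3x/((B+2)\log_2x)}.
\end{equation}
If $t\asymp x\log^Bx$ then $u\log u\sim(B+2)\log_2x$. Hence
\begin{equation}\label{smooth}
\#\{n\in[t]:n\text{ is $z$-smooth}\}=o(x/\log x)\qquad\text{whenever }t\ll x\log^Bx.
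\end{equation}

We also need some facts about the fibres of a polynomial.

\begin{lem}\label{fibres}
Let $f\in\Z[t]$ have degree at least $2$. There is a number $M(f)>1$ such that
\begin{equation}\label{mf}
\sum_{p\le t}\frac{M_p(f)}p=M(f)\log_2t+O(1)\qquad(t\ge3).
\end{equation}
For each large $p$, there are $\gg p$ residues $a\not\equiv0$ for which $f(n)\equiv a\pmod p$ has exactly $M_p(f)$ solutions.
\end{lem}

\begin{proof}
The formula \eqref{mf} is part of \cite[Theorem 2]{KK}. To see that $M(f)>1$, choose an integer $a\ne0$ such that $f-a$ has no repeated root. We have $M_p(f)\ge1$ for all large $p$, and $M_p(f)=\deg f$ for all large $p$ that split completely in the splitting field of $f-a$. The latter primes have positive density.

By a result of Birch and Swinnerton-Dyer \cite{BSD}, in the form given in \cite[Lemma 3]{KK}, for large $p$ and $j\le\deg f$ the number of $j$-tuples of distinct residues modulo $p$ on which $f$ is constant is either $0$ or $mp+O(\sqrt p)$ for some integer $m\ge1$. When $j=M_p(f)$ this number is not $0$. Each value of $f$ accounts for $O(1)$ tuples, and the last claim follows.
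\end{proof}

\section{Sieving a sparse set}\label{sec:sieve}

Put
\begin{equation}\label{wdef}
w:=(\log x)^{4\log_4x}.
\end{equation}
This exceeds every fixed power of $\log x$. In this section we reduce the three main theorems to the following statement.

\begin{thm}[Sieving an arbitrary set]\label{sparse}
Fix $A\ge1$ and put $c:=1/(500A^2)$. Let $V\subset[x^{3/2}]$, let $\PP$ be a set of at least $x/(A\log x)$ primes in $(x/2,x]$, and suppose that
\begin{equation}\label{sizes}
(\log x)^{-A}\le\sigma\le\frac c{\log x},\qquad\sigma\,\#V\le\frac{cx}{\log_2x}.
\end{equation}
Let $\cS$ be a finite set of primes exceeding $w$, and let $\bO_s$, $s\in\cS$, be independent random sets of integers with these properties.
\begin{itemize}
\item (Sparsity) $\PR(n\in\bO_s)\le A/s$ for all $n\in V$ and $s\in\cS$.
\item (Few coincidences) For distinct $n,n'\in V$, we have $\PR(n,n'\in\bO_s)\le A/s^2$ for all but at most $A\log x$ primes $s\in\cS$.
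\item (Uniformity) For all $n\in V$,
\begin{equation}\label{unif}
\sum_{s\in\cS}\PR(n\in\bO_s)=\log(1/\sigma)+O_{\le}(w^{-1/3}).
\end{equation}
\end{itemize}
Then, with probability $1-o(1)$, the set $V\setminus\bigcup_{s\in\cS}\bO_s$ can be covered by one residue class modulo each $p\in\PP$.
\end{thm}

\begin{proof}[Deduction of Theorems \ref{tuples} and \ref{polys}]
We treat the two theorems together. For Theorem \ref{tuples}, put $f(t):=\prod_i(t+h_i)$, $\ell:=k$, $\nu:=0$, $M_p:=M:=k$, and
\[
\Omega_p(a):=\{n\in\Z:f(n-a)\equiv0\pmod p\}.
\]
Call two integers \emph{linked} if their difference lies in $\cH-\cH$. For Theorem \ref{polys}, put $M_p:=M_p(f)$, $M:=M(f)$, and
\[
\Omega_p(a):=\{n\in\Z:f(n)\equiv a\pmod p\}.
\]
Here call $n,n'$ linked if $f(n)=f(n')$. In both cases $M>1$ and $\sum_{p\le t}M_p/p=M\log_2t+O(1)$, and the following hold.
\begin{itemize}
\item[(a)] $\Omega_p(0)=\{n:p\mid f(n)\}$. Each residue class modulo $p$ lies in $\Omega_p(a)$ for at least one, and at most $O(1)$, residues $a$.
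\item[(b)] For large $p$ there is a set $R_p$ of $\gg p$ residues $a$ for which $\Omega_p(a)$ consists of exactly $M_p$ classes and is disjoint from $\Omega_p(0)$.
\item[(c)] Each integer is linked to $O(1)$ others. If $n,n'\in[x^{3/2}]$ are not linked, there are only $O(\log x)$ primes $p$ for which some $\Omega_p(a)$ contains both.
\end{itemize}
For (b), take the residues outside $\cH-\cH$ in the first case, and use Lemma \ref{fibres} in the second. For (c), note that such a prime divides $\prod_{i,j}(n-n'+h_i-h_j)$ or $f(n)-f(n')$ respectively, which is a non-zero integer of size $x^{O(1)}$.

Let $c_1\in(0,1)$ be a small constant, and set
\begin{equation}\label{ydef}
y:=c_1\frac x{\log_2x}(\log x)^{\ell+M}\Lambda^{\nu-M}.
\end{equation}
It is enough to find residues $a_p$, $p\le x$, such that the sets $\Omega_p(a_p)$ cover $[y]$. Indeed, if $m\equiv-a_p\pmod p$ for all $p\le x$, then for each $n\in[y]$ the integer $f(m+n)$, respectively $m+f(n)$, has a prime factor at most $x$.

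Put $B:=\ell+M+1$, so that $x\le y\le x\log^Bx$. Define $z$ by \eqref{zdef}, and put $w_0:=(\log x)^{B+1}$. Then $w_0<w<z<\sqrt x$. Choose
\begin{itemize}
\item $a_p=0$ for $p\le w_0$ and for $z<p\le x/2$;
\item any $a_p\in R_p$ for $w_0<p\le w$;
\item $\mathbf{a}_s\in R_s$ uniformly and independently at random, for $s$ in the set $\cS$ of primes in $(w,z]$.
\end{itemize}
Write $\bO_s:=\Omega_s(\mathbf{a}_s)$ and
\begin{equation}\label{sigmadef}
\sigma:=\exp\Big(-\sum_{s\in\cS}\frac{M_s}s\Big)\asymp\Big(\frac{\log w}{\log z}\Big)^M=(\log x)^{-M+o(1)}.
\end{equation}

We set aside two exceptional subsets of $[y]$. Let $L_1,\dots,L_\ell\in\Z[t]$ be the distinct linear factors of $f$, taken primitive, so that $L_i(n)\mid f(n)$. The first exceptional set consists of those $n$ for which some $|L_i(n)|$ is zero or $z$-smooth. It has size $o(x/\log x)$ by \eqref{smooth}.

The second consists of those $n$ for which \eqref{unif} fails. By (a) and (b), the function $g_s(n):=\PR(n\in\bO_s)-M_s/s$ has period $s$, mean zero and size $O(1/s)$. For $s\ne s'$ the product $g_sg_{s'}$ has mean zero modulo $ss'$, so its sum over $[y]$ is $O(1)$. Therefore
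\[
\sum_{n\in[y]}\Big(\sum_{s\in\cS}g_s(n)\Big)^2\ll y\sum_{s\in\cS}\frac1{s^2}+z^2\ll\frac yw,
\]
and the second exceptional set has size $O(yw^{-1/3})=o(x/\log x)$.

Let $V$ be the set of non-exceptional $n\in[y]$ that are not covered by the deterministic choices of $a_p$. If $n\in V$, then $L_i(n)$ has a prime factor exceeding $z$, and hence one exceeding $x/2$. The complementary factor is $O(y/x)$, so it is smaller than $w_0$ in absolute value. It has no prime factor up to $w_0$, so it is $\pm1$. Thus $|L_i(n)|$ is a prime greater than $x/2$.

Consequently, modulo each prime $p\le\sqrt x$ beyond some fixed bound, $V$ avoids the following disjoint sets of classes: the $\ell$ roots of the $L_i$; the roots of each non-linear irreducible factor of $f$, if $p\le w_0$ or $p>z$; and the $M_p$ classes of $\Omega_p(a_p)$, if $w_0<p\le w$. By \eqref{ubs} and \eqref{landau},
\[
\#V\ll\frac y{(\log x)^\ell}\Big(\frac{\log z}{\log w_0\log x}\Big)^\nu\Big(\frac{\log w_0}{\log w}\Big)^M.
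\]
Since $\log w_0\log x/\log z\asymp\Lambda$, we find from \eqref{ydef} and \eqref{sigmadef} that
\begin{equation}\label{count}
\sigma\,\#V\ll y(\log x)^{-\ell-M}\Lambda^{M-\nu}=\frac{c_1x}{\log_2x},
\end{equation}
with an implied constant independent of $c_1$.

By (c) and greedy colouring, $V$ is a union of $D=O(1)$ sets $V_1,\dots,V_D$, none containing two distinct linked integers. Divide the primes in $(x/2,x]$ into sets $\PP_0,\dots,\PP_D$ whose sizes differ by at most one. We apply Theorem \ref{sparse} to $V_i$ and $\PP_i$ for $1\le i\le D$, with $A$ a large constant. Sparsity follows from (a) and (b), the bound on coincidences from (c), and uniformity from the definition of $V$. As $M>1$, the conditions \eqref{sizes} follow from \eqref{sigmadef} and \eqref{count} once $c_1$ is small in terms of $A$.

Hence there is a choice of the $\mathbf{a}_s$ for which what remains of $V$ is covered by one class modulo each prime of $\PP_1\cup\dots\cup\PP_D$. Cover the exceptional integers one at a time with primes of $\PP_0$. By (a), each class that we have used lies in some $\Omega_p(a_p)$, and the proof is complete.
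\end{proof}

\begin{proof}[Deduction of Theorem \ref{near}]
Put $y:=x\log^2x$ and $w_1:=\exp((\log_2x)^4)$, and define $z$ by \eqref{zdef} with $B=2$. Take the zero class for $p\le w$ and for $z<p\le x/2$. Since $2y/x<w$, an uncovered element of $[y]$ is either $z$-smooth or belongs to the set $V$ of primes in $(x/2,y]$. We have $\#V\ll x\log x$.

Let $\cS$ be the set of primes in $(w,z]$. Let $\bO_s$ be the union of two uniformly random classes modulo $s$ if $s\le w_1$, and a single such class otherwise, all choices being independent. Then $\PR(n\in\bO_s)$ equals $2/s-1/s^2$ or $1/s$ respectively, and $\PR(n,n'\in\bO_s)\le2/s^2$ unless $s\mid n-n'$. So \eqref{unif} holds, with no error, for a number
\[
\sigma\asymp\frac{\log w}{\log w_1}\cdot\frac{\log w}{\log z}\asymp\frac{(\log_4x)^2}{\log x\,\log_2x\,\log_3x}=o\Big(\frac1{\log x\log_2x}\Big).
\]
Thus \eqref{sizes} holds with $A=5$. Apply Theorem \ref{sparse} with the primes in $(x/2,3x/4]$. By \eqref{smooth}, the primes in $(3x/4,x]$ suffice to cover the smooth numbers one at a time.
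\end{proof}

\section{Using a covering theorem}\label{sec:cover}

\subsection{Heuristic discussion}

This subsection is motivation only. Suppose that each element of $V$ survives with probability $\sigma$, and that for each $p\in\PP$ we have partitioned $V$ into $N$ blocks, each within a class modulo $p$. If $p$ picks a fully surviving block $e$ with probability about $\sigma^{-\#e}/N$, then a given survivor is picked by about $\#\PP/(N\sigma)$ primes. This number does not depend on the survivor, however irregular $V$ may be, because each element lies in exactly one block for each $p$.

With blocks of size at most $r$ we may take $N=\#V/r+x$. The two upper bounds in \eqref{sizes} then say that each survivor is picked by a large constant number of primes on average. Independent choices would still miss a positive proportion of the survivors, whereas we can afford to miss only about one in $r$. We therefore work in rounds, each using only blocks that are still wholly uncovered. As $\sigma$ falls, fewer primes are needed to achieve the same coverage. The coverage can therefore grow very quickly from round to round, and so few rounds are needed that the errors remain small.

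\subsection{Statement of covering theorem}

The only property of the survivors that we use is the following.

\begin{definition}
A random subset $\bS$ of a finite set $V$ is \emph{$(\sigma,K,\eps)$-regular} if
\[
\PR(T\subset\bS)=(1+O_{\le}(\eps))\sigma^{\#T}
\]
for every $T\subset V$ with $\#T\le K$.
\end{definition}

\begin{thm}[Covering a regular set]\label{cover}
Let $A$, $V$, $\PP$ and $\sigma$ be as in Theorem \ref{sparse}, so that \eqref{sizes} holds. Let $\bS$ be a $(\sigma,\log^2x,w^{-1/4})$-regular random subset of $V$. Then, with probability $1-o(1)$, the set $\bS$ can be covered by one residue class modulo each $p\in\PP$.
\end{thm}

\begin{remark}
Neither upper bound in \eqref{sizes} can be relaxed by more than a constant factor. Take $V=[y]$ with $y\ge x$, and put each integer in $\bS$ independently with probability $\sigma$. Any choice of classes covers $O(y/\log x)$ elements of $V$, so we need $\sigma\ll1/\log x$. Suppose next that $\sigma y\le x$, and put $j:=\lceil3\log x/\log_2x\rceil$. A given class contains $j$ elements of $\bS$ with probability at most $3^j/j!=x^{-3+o(1)}$. There are at most $x^2$ classes, so with high probability none does, and we need $\sigma y\ll x/\log_2x$.
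\end{remark}

\subsection{Applying the covering theorem}

We deduce Theorem \ref{sparse} by checking that $\bS:=V\setminus\bigcup_s\bO_s$ is regular. Let $T\subset V$ with $\#T\le\log^2x$, and put $\theta_s:=\PR(T\cap\bO_s\ne\emptyset)$. By sparsity, $\theta_s\ll(\log^2x)/s=o(1)$ and $\sum_s\theta_s^2\ll(\log^4x)/w$. For distinct $n,n'\in T$, the first two properties of the $\bO_s$ give
\[
\sum_{s\in\cS}\PR(n,n'\in\bO_s)\ll\sum_{s>w}\frac1{s^2}+\frac{\log x}w\ll\frac{\log x}w.
\]
The Bonferroni inequalities and \eqref{unif} now yield
\[
\sum_{s\in\cS}\theta_s=\sum_{n\in T}\sum_{s\in\cS}\PR(n\in\bO_s)+O\Big(\frac{\log^5x}w\Big)=\#T\log(1/\sigma)+O(w^{-1/3}\log^2x).
\]
By independence,
\[
\PR(T\subset\bS)=\prod_{s\in\cS}(1-\theta_s)=\sigma^{\#T}\exp\big(O(w^{-1/3}\log^2x)\big)=(1+O_{\le}(w^{-1/4}))\sigma^{\#T}.
\]
So Theorem \ref{cover} applies, and Theorem \ref{sparse} follows.

\section{Proof of covering theorem}\label{sec:proof}

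The next lemma describes one round. Its output is again a regular set, so it can be iterated.

\begin{lem}[One round]\label{nibble}
Let $x$ be sufficiently large, and let $V$ and $I$ be finite sets. For each $p\in I$ let $\cB_p$ be a partition of $V$ into at most $N$ blocks, each of size at most $r$. Assume that any two distinct elements of $V$ share a block of $\cB_p$ for at most one $p$. Let $\bS\subset V$ be $(\sigma,K+3r,\eps)$-regular, where $K,r\ge1$ and $0<\sigma\le1$. Suppose that
\begin{equation}\label{params}
\begin{gathered}
K+3r\le\log^2x,\qquad x^{-1/10}\le\eps\le(\log x)^{-100},\qquad\sigma^{-r}\le x^{1/10},\\
\min(N,\#I)\ge x^{1/2},\qquad d:=\frac{\#I}{2N\sigma}\in[1,\log x].
\end{gathered}
\end{equation}
Then, on an extension of the probability space, there are random sets $\bfe_p\in\cB_p\cup\{\emptyset\}$ for $p\in I$, and $\bD,\bS'\subset V$, such that
\begin{itemize}
\item[(a)] $\bS\subset\bS'\cup\bD\cup\bigcup_{p\in I}\bfe_p$;
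\item[(b)] $\E\,\#\bD\le\eps^{1/5}\sigma\,\#V$;
\item[(c)] $\bS'$ is $(\sigma\exp(-d),K,\eps^{1/5})$-regular.
\end{itemize}
\end{lem}

\begin{proof}[Deduction of Theorem \ref{cover}]
Put
\[
r:=\Big\lfloor\frac{\log x}{10(A+1)\log_2x}\Big\rfloor,\qquad N:=\frac{\#V}r+x.
\]
For $p\in\PP$, cut each residue class of $V$ modulo $p$ into blocks of size $r$ and at most one smaller block. This gives a partition $\cB_p$ with at most $N$ blocks. Two distinct elements of $V$ share a block for at most one $p$, since a product of two primes of $\PP$ exceeds $x^{3/2}$. By \eqref{sizes} and the value of $c$,
\begin{equation}\label{budget}
6N\sigma\le6(20A+21)\frac{cx}{\log x}\le\frac{\#\PP}2.
\end{equation}

We next fix the sizes of the rounds. Start with $D_0:=0$. As long as $D_j<\log_2x$, define
\begin{gather*}
\sigma_j:=\sigma\exp(-D_j),\qquad\delta_j:=\min\big(\exp(D_j/2),\log_2x\big),\\
n_j:=\lceil2N\sigma_j\delta_j\rceil,\qquad d_j:=\frac{n_j}{2N\sigma_j},\qquad D_{j+1}:=D_j+d_j.
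\end{gather*}
Here $\sigma_j\ge(\log x)^{-A-1}$, so that $\sigma_j^{-r}\le x^{1/10}$, $n_j\ge x^{1/2}$ and $1\le\delta_j\le d_j\le\delta_j+1$. In particular $D_j\ge j$. Let $J$ be the first index with $D_J\ge\log_2x$, and put $\sigma_J:=\sigma\exp(-D_J)$.

We claim that
\begin{equation}\label{rounds}
J\le\log_6x+9.
\end{equation}
If $j+1<J$ then $\delta_j<\log_2x$, and so $D_{j+1}\ge\exp(D_j/2)$. Since $\exp(t/2)\ge2t$ for $t\ge5$, it follows that $D_{j+2}\ge\exp(D_j)$ for $5\le j<J-2$. Put $j_0:=\lceil\log_6x\rceil$. If $J>j_0+8$, four applications of this inequality give $D_{j_0+8}\ge\log_2x$, contrary to the definition of $J$. This proves \eqref{rounds}.

We have
\[
\sum_{j<J}n_j\le J+2N\sigma\sum_{j\ge0}\exp(-j/2)\le6N\sigma.
\]
By \eqref{budget}, there are disjoint sets $I_0,\dots,I_{J-1}\subset\PP$ with $\#I_j=n_j$, leaving at least half of $\PP$ unused.

Put $K_j:=\log^2x-3rj$ and $\eps_j:=(\log x)^{-5^{-j}\log_4x}$, so that $\eps_0=w^{-1/4}$. By \eqref{rounds} we have $5^J\ll(\log_5x)^2=o(\log_4x)$. Hence $K_j\ge1$ and $x^{-1/10}\le\eps_j\le(\log x)^{-100}$ for all $j\le J$.

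Starting from $\bS_0:=\bS$, we may therefore apply Lemma \ref{nibble} for $j=0,\dots,J-1$ in turn, with index set $I_j$. At step $j$ it is applied to a $(\sigma_j,K_j,\eps_j)$-regular set $\bS_j$, and it produces a set $\bD_j$ and a $(\sigma_{j+1},K_{j+1},\eps_{j+1})$-regular set $\bS_{j+1}$. The part of $\bS$ outside the chosen blocks is contained in $\bS_J\cup\bD_0\cup\dots\cup\bD_{J-1}$. The expected size of this set is at most
\[
\Big(\frac2{\log x}+\frac J{(\log x)^{100}}\Big)\sigma\,\#V\ll\frac x{\log x\log_2x}.
\]
By Markov's inequality, with probability $1-o(1)$ it has at most $\#\PP/2$ elements, and these can be covered individually by the unused primes. Each block $\bfe_p$ lies in a single class modulo $p$, so the theorem follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{nibble}]
For a block $e$ and an index $p\in I$, define
\[
\bW(e):=\sigma^{-\#e}1_{e\subset\bS},\qquad\bZ_p:=\frac1N\sum_{e\in\cB_p}\bW(e).
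\]
Conditionally on $\bS$, choose the $\bfe_p$ independently as follows. If $\bZ_p>2$, put $\bfe_p:=\emptyset$. Otherwise let $\bfe_p$ equal each $e\in\cB_p$ with probability $\bW(e)/(2N)$, and be empty with the remaining probability.

For $v\in V$ let $e_p(v)$ be the block of $\cB_p$ containing $v$, and set
\begin{equation}\label{degree}
\bd(v):=\sum_{p\in I}\PR(v\in\bfe_p\mid\bS)=\frac d{\#I}\sum_{p\in I}\sigma\bW(e_p(v))1_{\bZ_p\le2}.
\end{equation}
Define
\[
\bD:=\{v\in\bS:|\bd(v)-d|>\eps^{1/4}\},\qquad\bS':=\bS\setminus\Big(\bD\cup\bigcup_{p\in I}\bfe_p\Big).
\]
Then (a) holds, and $\bD$ is determined by $\bS$.

Write $\PR_U$ and $\E_U$ for probability and expectation conditioned on $U\subset\bS$. By regularity,
\begin{equation}\label{cond}
\PR_U(F\subset\bS)=(1+O(\eps))\sigma^{\#(F\setminus U)}\qquad\text{if }\#(U\cup F)\le K+3r.
\end{equation}
We always have $\bW(e)\le\sigma^{-r}$. Terms estimated in this trivial way will be negligible, because \eqref{params} gives
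\begin{equation}\label{tiny}
\frac{(\log x)^{10}\sigma^{-2r}}{\min(N,\#I)}\le\eps.
\end{equation}

We first show that
\begin{equation}\label{zp}
\PR_U(\bZ_p>2)\ll\eps\qquad(p\in I,\ \#U\le K+r).
\end{equation}
At most $\#U$ blocks of $\cB_p$ meet $U$, and by \eqref{tiny} they contribute at most $\eps$ to $\bZ_p$. Let $\bZ'$ be the contribution of the other blocks, and let $\beta N$ be their number, so that $\beta\le1$. These blocks are disjoint from $U$ and from each other. By \eqref{cond}, and \eqref{tiny} for the diagonal terms,
\[
\E_U\bZ'=\beta+O(\eps),\qquad\E_U(\bZ')^2=\beta^2+O(\eps).
\]
Thus $\E_U(\bZ'-\beta)^2\ll\eps$. Since $\bZ_p>2$ forces $\bZ'-\beta>1/2$, we obtain \eqref{zp}.

Next, let $T\subset V$ with $\#T\le K$, and let $v\in T$. We show that
\begin{equation}\label{bad}
\PR_T(v\in\bD)\ll d\eps^{1/4}.
\end{equation}
Put $\bX_p:=\sigma\bW(e_p(v))$, and let $\bX$ be the average of $\bX_p$ over $p\in I$. By hypothesis the sets $e_p(v)\setminus\{v\}$ are pairwise disjoint, so at most $K$ of them meet $T$. If $p\ne p'$ and neither of the corresponding sets meets $T$, then \eqref{cond} gives
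\[
\E_T\bX_p=1+O(\eps),\qquad\E_T\bX_p\bX_{p'}=1+O(\eps).
\]
The remaining indices, and the remaining pairs of indices, form a proportion $O(K/\#I)$ of the total. By \eqref{tiny}, both $\E_T\bX$ and $\E_T\bX^2$ are $1+O(\eps)$, and hence
\begin{equation}\label{conc}
\E_T|\bX-1|\ll\eps^{1/2}.
\end{equation}
Moreover $\bX_p$ is a constant multiple of the indicator of $e_p(v)\subset\bS$. So \eqref{zp} gives
\[
\E_T\big(\bX_p1_{\bZ_p>2}\big)=(\E_T\bX_p)\,\PR_{T\cup e_p(v)}(\bZ_p>2)\ll\eps\,\E_T\bX_p.
\]
Averaging over $p$ and using \eqref{degree} and \eqref{conc}, we find that $\E_T|\bd(v)-d|\ll d\eps^{1/2}$. Now \eqref{bad} follows from Markov's inequality.

By \eqref{params},
\begin{equation}\label{loss}
Kd\eps^{1/4}\le(\log x)^{-2}\eps^{1/5}.
\end{equation}
Taking $T=\{v\}$ in \eqref{bad} gives $\PR(v\in\bD)\ll\sigma d\eps^{1/4}$, and summing over $v$ proves (b).

It remains to prove (c). Let $T\subset V$ with $\#T\le K$, and let $\mathcal{E}$ be the event that $T\subset\bS\setminus\bD$. By regularity, \eqref{bad} and a union bound,
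\begin{equation}\label{event}
\PR(\mathcal{E})=\big(1+O(Kd\eps^{1/4})\big)\sigma^{\#T}.
\end{equation}
Condition on a value of $\bS$ for which $\mathcal{E}$ holds, and let $\pi_p$ be the conditional probability that $\bfe_p$ meets $T$. Each block is chosen with probability at most $\sigma^{-r}/N$, and each pair of elements of $T$ shares a block for at most one $p$. The Bonferroni inequalities and \eqref{tiny} therefore give
\[
\sum_{p\in I}\pi_p=\sum_{v\in T}\bd(v)+O\Big(\frac{K^2\sigma^{-r}}N\Big)=d\,\#T+O(K\eps^{1/4}).
\]
Also $\pi_p\le K\sigma^{-r}/N$, so $\sum_p\pi_p^2\ll K^2d\sigma^{-r}/N\le\eps$. The $\bfe_p$ are conditionally independent, and so the conditional probability that $T\subset\bS'$ equals
\[
\prod_{p\in I}(1-\pi_p)=\big(1+O(K\eps^{1/4})\big)\exp(-d\,\#T).
\]
If $\mathcal{E}$ fails then $T\not\subset\bS'$. Combining this with \eqref{event} and \eqref{loss}, we conclude that
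\[
\PR(T\subset\bS')=\big(1+O_{\le}(\eps^{1/5})\big)\big(\sigma\exp(-d)\big)^{\#T}.
\]
This is (c). The lemma is proved, and with it Theorems \ref{tuples}, \ref{polys} and \ref{near}.
\end{proof}

\end{document}
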